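\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amssymb,amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rem}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\lp}{\lessapprox}
\newcommand{\e}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\QED}{ Q.E.D.\par\medskip}

\title{A FU\v CIK SPECTRUM WITH INTERIOR POINTS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We study the asymmetric Dirichlet problem
\begin{equation}\label{fucik}
-\Delta u=au^+-bu^-\ \mbox{ in }\Omega,\qquad u=0\ \mbox{ on }\partial\Omega,
\end{equation}
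where $\Omega$ is a bounded domain in $\R^N$ and $u^\pm=\max\{\pm u,0\}$. The pairs $(a,b)$ for which (\ref{fucik}) admits a solution $u\not\equiv0$ form the Fu\v cik spectrum $\Sigma$ of $\Omega$.

For $N=1$, $\Sigma$ consists of two lines and a sequence of decreasing curves (cf. \cite{Da1}, \cite{Fu}). This structure is very robust. Alif and Gossez \cite{AG} showed that one still obtains countably many monotone $C^1$ curves for a Sturm--Liouville operator with two weights which are merely continuous and may change sign.

For $N\ge2$ several parts of the same picture are known. There is a first nontrivial curve (cf. \cite{DG}, and \cite{ACCG} for indefinite weights), and there are infinitely many further curves (cf. \cite{MP}). Near a simple eigenvalue, $\Sigma$ reduces to one or two curves (cf. \cite{GK}, \cite{Ru}). Near a multiple eigenvalue it lies between two extreme curves (cf. \cite{Sc}), and it is locally a finite union of curves under nondegeneracy conditions (cf. \cite{BFS}; cf. also \cite{Da3} for complications which occur even generically). None of these results excludes that $\Sigma$ contains a disc. Whether this can happen is the \emph{open set problem} for jumping nonlinearities. Dancer \cite{Da2} proved that it does not happen for a generic domain.

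Our main purpose is to show that it can happen. We prove in Theorem \ref{main} that \emph{in every dimension $N\ge2000$ there are uniformly convex domains of class $C^{[N/6]}$, arbitrarily close to the ball in that class, whose Fu\v cik spectrum has nonempty interior}. Thus there is no finite $k$ for which $C^k$ regularity of the boundary, even combined with convexity, forces $\Sigma$ to be nowhere dense or of measure zero. The numbers $2000$ and $6$ are not optimized. The construction does, however, require a large dimension and a finite degree of smoothness, and we make no claim about interior points for small $N$ or for $C^\infty$ domains.

The one-dimensional picture also fails for smooth domains, and already in $\R^3$. We prove in Theorem \ref{cantor} that \emph{for every $N\ge3$ there is a uniformly convex $C^\infty$ domain for which $\Sigma$ contains a Cantor subset of a line of slope one}. This spectrum cannot be covered by countably many nonincreasing curves.

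Our approach is to view points of $\Sigma$ as critical values of a function of $N-1$ variables, and to deform the ball until this function becomes a counterexample to Sard's theorem of the type found by Whitney \cite{Wh}. To first order, a deformation acts on the function like a Radon transform along the traces of the nodal sets on the boundary. This allows us to move $M$ critical values independently. To fill an interval, each of them has to be moved by more than $1/M$, so the sizes of the individual deformations add up to more than $1$. We keep their sum small by choosing them at random, as in \cite{SZ}. The second order effect of the sum is still too large to be corrected afterwards. Its mean value can be computed in advance, and we compensate for it at an earlier stage of the construction. We also use a variant of the partial hodograph method \cite{KN}, Hadamard's variational formulas (cf. \cite{He}) and smoothing operators in the manner of \cite{Na}.

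Sections 2 and 3 are preliminary: they introduce the reduced function and compute its variations. The elementary deformations are built in section 4. Section 5 treats smooth domains, and section 6 the open set problem.

\section{The reduced function}

Let $N\ge3$ and $n=N-1$. Let $B$ be the unit ball of $\R^N$ and $S=\partial B$. We write $x=|x|\theta$ and $r=1-|x|$, and call $\{0\le r\le1/4\}$ the collar. \emph{All functions on $B$ and $S$ are taken even in the last coordinate.} The norm of $C^l(S)$ is denoted by $\|\cdot\|_l$.

For $\|h\|_{10}$ small, let $\Omega_h$ be the uniformly convex domain with support function $1+h$. It is the image of $B$ under the diffeomorphism
$$
T_h(x)=x+\zeta(|x|)\big(h(\theta)\theta+\nabla h(\theta)\big),
$$
where $\zeta$ is smooth, vanishes on $[0,1/2]$ and equals $1$ on $[3/4,1]$. The outer normal at $T_h(\theta)$ is $\theta$. In the collar, $DT_h$ is symmetric and $DT_h\,\theta=\theta$.

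Let $\lambda_1<\lambda_2$ be the first two Dirichlet eigenvalues of $B$ and let $\varphi=\varphi(|x|)>0$ be a first eigenfunction. Denote by $f_l(|x|)$ the radial factor of the regular solutions of $-\Delta u=\lambda_2u$ of angular degree $l$. We take $f_l$ positive for small $|x|>0$, and $f_1=-f_0'$. The eigenspace of $\lambda_2$ in our class of functions is spanned by $f_1\theta_1,\dots,f_1\theta_n$. Put $u_0=f_1\theta_1$ and fix a radial $\chi\in C_c^\infty(|x|<1/2)$ with $\int\chi x_1u_0=1$.

For $t=(s,\xi')\in\R\times\R^{n-1}$ and $\xi=(1,\xi')$, we look for $u$, $\mu\in\R$ and $\beta\in\R^n$ such that
\begin{equation}\label{red}
\left\{\begin{array}{l}
-\Delta u=\mu u+s|u|+\chi\,\beta\cdot x\ \mbox{ in }\Omega_h,\qquad u=0\ \mbox{ on }\partial\Omega_h,\\[1mm]
\int\chi x_iu=\xi_i\quad(1\le i\le n),\qquad\beta\cdot\xi=0.
\end{array}\right.
\end{equation}
Here $\beta\cdot x=\sum_{i\le n}\beta_ix_i$. For $(t,h)=0$ one has the solution $(u_0,\lambda_2,0)$. Since $|u|$ is not a smooth function of $u$, we make two changes of unknown.

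First write $(\det DT_h)^{1/2}\,u\circ T_h=\varphi v$. The equation becomes
\begin{equation}\label{eqv}
P_hv:=-\varphi^{-2}\dv(\varphi^2A_h\nabla v)+V_hv=\mu v+s|v|+\varphi^{-1}\chi\,\beta\cdot x,
\end{equation}
with $A_h=(DT_h^{\,*}DT_h)^{-1}$. Because $A_h\nabla\varphi=\nabla\varphi$ in the collar, $A_h$ and $V_h$ are smooth functions of $x\in\bar B$ and of the $4$-jet of $h$ at $\theta$. In the collar, $P_h$ is the sum of a tangential operator and of
$$
-\partial_r^2-(2/r)\partial_r-r\,b_0(r)\partial_r,\qquad b_0\mbox{ smooth}.
$$
If $r=|z|$ with $z\in\R^3$, this is $-\Delta_z-b_0(|z|)z\cdot\nabla_z$. Consider the closed manifold obtained from $\bar B\times S^2$ by collapsing $S^2$ over each point of $S$, with coordinates $(\theta,z)$ over the collar. Then $P_h$ is the restriction to $O(3)$-invariant functions of a uniformly elliptic operator with Lipschitz coefficients on this manifold. The invariant $C^{2,1/2}$ functions form the space
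$$
\X=\{v\in C^{2,1/2}(\bar B):\partial_rv=0\mbox{ on }S\}.
$$
By Schauder theory, $P_h:\X\to C^{0,1/2}(\bar B)$ is Fredholm of index $0$.

Next we fix the nodal set. Let $v_0=u_0/\varphi\in\X$. On the part of $S$ where $\theta_N>0$ and $\theta_1^2+\dots+\theta_n^2<1/4$ we use the coordinates $(\theta_1,\theta')$, $\theta'=(\theta_2,\dots,\theta_n)$. Choose a smooth vector field $Z$ on $\bar B$, invariant under the reflection in $x_N$, with $Zx_1>0$ on $\{x_1=0\}$. We require that in the collar $Z$ is a vector field on $S$, independent of $r$ and equal to $\partial/\partial\theta_1$ in the above chart. Fix $\Lambda$ so large that $Zv_0+\Lambda v_0^2>0$ on $\bar B$. For small $w\in\X$, let $\Phi(y)$ be the point reached from $y$ by following $Z$ during the time $w(y)$. Then $\Phi$ is a diffeomorphism of $\bar B$, and we define $v\in\X$ by
\begin{equation}\label{hod}
v\circ\Phi=v_0\exp(-\Lambda v_0w).
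\end{equation}
In particular $\sgn v(\Phi(y))=\sgn y_1$.

\begin{lem}\label{exist}
There is $\e_0>0$ such that for $|t|,\|h\|_{10}<\e_0$, problem (\ref{red}) has a solution of the form (\ref{hod}). The map $(t,h)\mapsto(w,\mu,\beta)\in\X\times\R\times\R^n$ is $C^3$ with bounded derivatives and sends $0$ to $(0,\lambda_2,0)$. If $h$ is smooth, $0<\delta_0\le1$ and
\begin{equation}\label{reg}
\|h\|_l\le K_l\,\delta_0^{10-l}\qquad(l>10),
\end{equation}
then, with constants depending only on $N$, $\gamma$ and the sequence $(K_l)$,
\begin{equation}\label{tame}
\|\partial_t^\gamma(w,\mu,\beta)\|\le C_\gamma\,\delta_0^{1-|\gamma|}\qquad(\gamma\ne0).
\end{equation}
\end{lem}

\pf Compose (\ref{eqv}) with $\Phi$ and change variables in the constraints. Since $|v|\circ\Phi=|v_0|\exp(-\Lambda v_0w)$, the resulting map, with values in $C^{0,1/2}\times\R^n\times\R$, is built from smooth operations and from the composition of the $4$-jet of $h$ with $\Phi$. It is therefore $C^3$ in $(w,\mu,\beta,t,h)$ for $h\in C^{10}$. Its derivatives of order $l\ge1$ in $(w,\mu,\beta,t)$ are bounded by $C_l(1+\|h\|_{l+6})$.

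Its derivative in $(w,\mu,\beta)$ at the base point is
\begin{equation}\label{lin}
\Big((P_0-\lambda_2)\dot v-\dot\mu v_0-\varphi^{-1}\chi\,\dot\beta\cdot x,\ \ \big({\textstyle\int}\chi x_i\varphi\dot v\big)_{i\le n},\ \ \dot\beta_1\Big),
\end{equation}
where $\dot v=-(Zv_0+\Lambda v_0^2)\dot w$. This operator has index $0$. If (\ref{lin}) vanishes, testing against the eigenfunctions of $\lambda_2$ gives $\dot\beta=0$ and $\dot\mu=0$, and then the constraints give $\dot v=0$. So the implicit function theorem applies.

Finally, apply $\partial_t^\gamma$ to the equation. By (\ref{reg}) and induction, each term not containing $\partial_t^\gamma(w,\mu,\beta)$ is bounded by $C\delta_0^{1-l}\prod_{i\le l}\delta_0^{1-|\gamma_i|}$ with $\gamma_1+\dots+\gamma_l=\gamma$. This gives (\ref{tame}).\QED

It follows from (\ref{hod}) that $u\in C^2(\bar\Omega_h)$, and that $u\circ T_h$ is a $C^1$ function of $(t,h)$ with values in $C^1(\bar B)$. This justifies the differentiations of (\ref{red}) made below.

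\begin{defi}{\rm
The \emph{reduced function} is $F_h(t):=\mu$. We call $h$ \emph{$\delta_0$-regular} if $\|h\|_{10}\le\e_0/2$ and (\ref{reg}) holds, where the $K_l$ are the constants of (\ref{smooth}) below. They depend only on $N$ and $l$.}
\end{defi}

\begin{lem}\label{crit}
If $\nabla_{\xi'}F_h(t)=0$ and $\mu=F_h(t)$, then $(\mu+s,\mu-s)$ belongs to the Fu\v cik spectrum of $\Omega_h$. Moreover $F_0(t)=\mu_0(s)$ does not depend on $\xi'$.
\end{lem}

\pf By (\ref{red}), $\mu\int u^2=\int|\nabla u|^2-s\int u|u|$. Differentiation gives $\partial_{\xi_i}\mu\int u^2=2\beta_i$ for $i\ge2$. If these numbers vanish, then $\beta=0$ because $\beta\cdot\xi=0$, and $u$ solves (\ref{fucik}).

The linearization of (\ref{red}) at the base point is also invertible from $H_0^1\times\R\times\R^n$ to $H^{-1}\times\R^n\times\R$, and the remaining terms have a small Lipschitz constant. After reducing $\e_0$, the solution is thus locally unique in this space. The last assertion follows by rotating and rescaling $u$.\QED

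We write $w_t$, $\Phi_t$ when the dependence on $t$ matters. For $|\theta_1|,|\theta'|\le1/4$, the zero set of $v$ on $S$ is the graph
$$
\theta_1=\Gamma_t(\theta'):=w_t(0,\theta').
$$
Put $Y_t(\theta')=\nabla_t\Gamma_t(\theta')\in\R^n$.

\begin{lem}\label{move}
For $(t,h)=0$ one has $Y_t(\theta')=(\tau_0,-\theta')$ with a constant $\tau_0\ne0$.
\end{lem}

\pf For $s=0$ and $h=0$, $u=f_1\,\xi\cdot\theta$, so that $\Gamma_t=-\xi'\cdot\theta'$. Let $\dot u=\partial_su$ at $(t,h)=0$. Since $|u_0|$ is orthogonal to the eigenspace of $\lambda_2$, we have $(-\Delta-\lambda_2)\dot u=|u_0|$, and $\dot u$ depends only on $|x|$ and $|x_1|$. We must show that the constant value of $\partial_\nu\dot u$ on the equator $\{\theta_1=0\}$ is not zero.

Expand $|\theta_1|=\sum q_l$ in spherical harmonics; only even $l$ occur. Green's formula gives
$$
\partial_\nu\dot u=-\sum m_lq_l,\qquad m_l=\frac1{f_l(1)}\int_0^1f_1f_l\,\varrho^n\,d\varrho.
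$$
For $l\ge2$ the first Dirichlet eigenvalue of angular degree $l$ exceeds $\lambda_2$. Hence $f_l>0$ on $]0,1]$ and $m_l>0$. For $l=0$ we have $f_0'(1)=0$ and $\lambda_2f_0(1)=f_1'(1)<0$. The derivative of $\varrho^{n+1}(f_0'^2+\lambda_2f_0^2)+(n-1)\varrho^nf_0f_0'$ is $2\lambda_2\varrho^nf_0^2$, so $\int_0^1f_0^2\varrho^n=f_0(1)^2/2$. Consequently
$$
\int_0^1f_1f_0\,\varrho^n=-\frac{f_0(1)^2}2+\frac n2\int_0^1f_0^2\varrho^{n-1}>\frac{n-2}4f_0(1)^2\ge0,
$$
and $m_0<0$. Now $(\Delta_S+n)|\theta_1|$ is twice the surface measure of the equator. Pairing it with $\partial_\nu\dot u\in H^1(S)$, we get
$$
2\int_{\theta_1=0}\partial_\nu\dot u=\sum_{l\ \rm even}\big(l(l+n-1)-n\big)\,m_l\,\|q_l\|_{L^2}^2>0.
$$
This proves the lemma.\QED

We reduce $\e_0$ once and for all so that $\|w_t\|_{C^2}<1/100$ and $Y_t$ is as close to $(\tau_0,-\theta')$ in $C^2$ as is needed below. In particular, pointwise in $\theta'$,
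\begin{equation}\label{transv}
|\Gamma_t-\Gamma_{t_0}|+|\nabla_{\theta'}(\Gamma_t-\Gamma_{t_0})|\ge c\,|t-t_0|.
\end{equation}
Distances between parameters are measured in the maximum norm, and $Q(t,R)$ is the closed cube of centre $t$ and half side $R$. From now on $t$ lies in a fixed closed cube $\T\subset\{|t|<\e_0,\ s>0\}$ of side less than $1/2$. We also fix strictly smaller concentric cubes $\T''\subset\T'\subset\T$.

\section{Variations of the reduced function}

We denote by $D$ the differentiation with respect to $h$. Let $p(\theta)=\partial_\nu u(T_h\theta)$ and $J=\det DT_h|_S$, so that $pJ^{1/2}=\varphi'(1)v$. The derivative $(u',\mu',\beta')$ of the solution in a direction $k$, taken at a fixed point of space, satisfies
\begin{equation}\label{shape}
\left\{\begin{array}{l}
-\Delta u'=(\mu+s\sgn u)u'+\mu'u+\chi\,\beta'\cdot x\ \mbox{ in }\Omega_h,\\[1mm]
u'=-kp\ \mbox{ on }\partial\Omega_h,\qquad\int\chi x_iu'=0\ \ (i\le n),\qquad\beta'\cdot\xi=0.
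\end{array}\right.
\end{equation}
Testing against $u$ gives Hadamard's formula
\begin{equation}\label{had}
DF_h(t)[k]=-\|u\|_{L^2}^{-2}\int_Sp^2Jk=-\varphi'(1)^2\|u\|_{L^2}^{-2}\int_Sv^2k.
\end{equation}

\begin{lem}\label{second}
Uniformly in $t$ and $h$,
$$
|D^2F_h(t)[k,\tilde k]|\le C\|k\|_{H^2}\|\tilde k\|_{H^2},\qquad
|D^3F_h(t)[k,\tilde k,\tilde k]|\le C\|k\|_{H^2}\|\tilde k\|_{10}^2.
$$
\end{lem}

\pf The weak form of (\ref{shape}) is a small perturbation of the invertible problem at $(t,h)=0$. Hence
\begin{equation}\label{weak}
\|u'\|_{H^1}+|\mu'|+|\beta'|+\|\partial_\nu u'\|_{H^{-1/2}}\le C\|k\|_{H^1(S)}.
\end{equation}
One has $Dp[k]=\partial_\nu u'+\nabla^2u(\theta,k\theta+\nabla k)$, and $DJ[k]$ is a linear expression in the $2$-jet of $k$ with bounded coefficients. The first bound follows by differentiating (\ref{had}). For the second, substitute $\theta=\Phi_t(y)$ in the last integral of (\ref{had}). The integrand becomes $k\circ\Phi_t$ times a smooth function of $(y,w,\nabla w)$, and $\|u\|_{L^2}^2=\int\varphi^2v^2$ is a smooth function of $w$. Now differentiate twice and use Lemma \ref{exist}.\QED

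Finer information is available where the boundary has not yet been deformed. A \emph{window} is a set
$$
W=\{|\theta_1|<1/8,\ |\theta'-\theta_*'|<\ell\}\subset\{|\theta'|<1/8\}
$$
in our chart. For $0<c<1$, $cW$ is its contraction about its centre. Functions supported in $W$ are extended evenly to $S$. \emph{Until the end of section 4 we assume that}
\begin{equation}\label{stand}
\delta\le\delta_0,\qquad\ell\ge1/|\log\delta|,\qquad h\mbox{ is $\delta_0$-regular},\qquad h=0\mbox{ on }W,
\end{equation}
where $\delta>0$ is small. We write $X\lp X'$ if $X\le C_\epsilon\delta^{-\epsilon}X'$ for every $\epsilon>0$. In particular $\ell^{-L}\lp1$ for each $L$. A quantity is \emph{negligible} if it is $O(\delta^L)$ for every $L$. The constants may depend on $N$, on orders of differentiation and on fixed exponents, but not on $h,W,\delta,\delta_0,t$.

The Landau--Kolmogorov interpolation inequality gives the following principle, for fixed $L,L'\in\R$ and a function $f$ on a cube of side at least $d$:
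\begin{equation}\label{interp}
\begin{array}{c}
\mbox{if }|f|\lp\delta^{L'}\mbox{ and }|\partial^\gamma f|\lp\delta^{-L}d^{-|\gamma|}\mbox{ for all }\gamma,\\[1mm]
\mbox{then }|\partial^\gamma f|\lp\delta^{L'}d^{-|\gamma|}\mbox{ for all }\gamma.
\end{array}
\end{equation}

For $k$ supported in $W$, (\ref{had}) reads
$$
DF_h(t)[k]=\int\kappa_t(\theta_1-\Gamma_t(\theta'),\theta')\,k\,d\theta_1d\theta',
$$
where $\kappa_t(\sigma,\theta')$ is the value of $-2\varphi'(1)^2\|u\|_{L^2}^{-2}v^2/\theta_N$ at $(\sigma+\Gamma_t(\theta'),\theta')$.

\begin{lem}\label{kernel}
On $\frac34W$ the following estimates hold.
\begin{enumerate}
\item[(i)] $|\partial_{y_1}^i\partial_{y'}^\alpha\partial_t^\gamma w_t|\lp\delta_0^{-(|\gamma|-1)^+}$ for $i\le2$. In particular $|\partial_{\theta'}^\alpha\partial_t^\gamma\Gamma_t|\lp\delta_0^{-(|\gamma|-1)^+}$.
\item[(ii)] $|(\sigma\partial_\sigma)^l\partial_{\theta'}^\alpha\partial_t^\gamma\kappa_t|\lp\delta_0^{-|\gamma|}$.
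\item[(iii)] There is a polynomial $\pi_{t,\theta'}$ of degree at most $4$, with coefficients $\lp1$, such that
$$
\big|\kappa_t(\sigma,\theta')-\pi_{t,\theta'}(\sigma)-c_t(\theta')\,\sigma^3|\sigma|\big|\lp|\sigma|^{9/2}.
$$
Here $C^{-1}\le c_t\le C$, and $c_t$ is uniformly Lipschitz in $t$.
\end{enumerate}
\end{lem}

\pf Over $W$ we have $P_h=P_0$ and $\Phi_t(y)=(y_1+w_t,y')$. So, in the coordinates $(y,z)$ over $\frac9{10}W$, $w_t$ solves a uniformly elliptic quasilinear equation in which $h$ does not appear. Its coefficients are smooth in $(y,|y_1|,w,\nabla w,\mu,s)$ and, together with their derivatives in these variables, Lipschitz in $z$. This structure is preserved by the commuting vector fields $\mathcal V=(y_1\partial_{y_1},\partial_{y'})$ and by their flows.

Apply $\mathcal V^\alpha\partial_t^\gamma$ to the equation, using difference quotients along the flows. We get a linear elliptic equation for $\mathcal V^\alpha\partial_t^\gamma w$ with bounded $C^{0,1/2}$ coefficients. Its right-hand side is a sum of products of $t$-derivatives of $\mu$ and of derivatives of order at most $2$ of earlier functions $\mathcal V^{\alpha'}\partial_t^{\gamma'}w$. In each product the total order in $t$ is at most $|\gamma|$. Starting from (\ref{tame}), induction and the interior Schauder estimates on slightly decreasing windows give
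\begin{equation}\label{conormal}
\|\mathcal V^\alpha\partial_t^\gamma w\|_{C^{2,1/2}}\le C\ell^{-C}\delta_0^{-(|\gamma|-1)^+}\quad\mbox{over }\tfrac78W,
\end{equation}
with $C=C(\alpha,\gamma)$. This proves (i).

By (\ref{hod}) and (\ref{conormal}), the kernel satisfies (ii) with $y_1$ in place of $\sigma$. The two variables have the same sign and
$$
\log|\sigma|=\log|y_1|+\log\Big(1+\int_0^1\partial_1w_t(\tau y_1,y')\,d\tau\Big).
$$
The derivative of the right-hand side in $\log|y_1|$ is close to $1$. The derivatives of the last term in $(\log|y_1|,y',t/\delta_0)$ are all $\lp1$. This gives (ii).

For (iii), let $x_0\in S$ have coordinates $(\Gamma_t(\theta'),\theta')$ and put $\mathcal L(x)=\nabla v(x_0)\cdot x$. Since $\partial_rv=0$ on $S$, $\mathcal L(x_0)=0$. In a ball $B(x_0,c\ell)$ the domain $\Omega_h$ coincides with $B$, and $u=\varphi v=\varphi\mathcal L+O(|x-x_0|^3)$. As $\varphi$ is radial and $|\mathcal L|^3$ is homogeneous,
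$$
\Delta(\varphi|\mathcal L|^3)=6|\nabla\mathcal L|^2\varphi|\mathcal L|+O(|\mathcal L|^3).
$$
Let $\tilde u$ be the product of $u+s\varphi|\mathcal L|^3/(6|\nabla\mathcal L|^2)$ with a cut-off function for this ball. Then $\tilde u=0$ on $S$ and $-\Delta\tilde u=\mu\varphi\mathcal L+f$ in $B$, with $|f|\lp|x-x_0|^3$.

We compute $\partial_\nu\tilde u(\theta)$ by means of the Poisson kernel of $B$, whose $\theta$-derivatives of order $l$ are $O(|x-\theta|^{1-N-l})$. The term $\mu\varphi\mathcal L$ contributes a smooth function. For $f$, subtract from the kernel its cubic Taylor polynomial at $\theta=x_0$, and split the integral at $|x-x_0|=2\varrho$, where $\varrho=|\theta-x_0|$. The two parts are $\lp\varrho^4$ and $\lp\varrho^4|\log\varrho|$. Thus, with $v_1=\partial_{\theta_1}v(x_0)>0$,
$$
\Big|v(\sigma+\Gamma_t,\theta')-v_1\sigma-v_2\sigma^2-v_3\sigma^3+\frac{s\,v_1^3|\sigma|^3}{6|\nabla v(x_0)|^2}\Big|\lp|\sigma|^{7/2}
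$$
for some $|v_2|,|v_3|\lp1$. (For $|\sigma|\ge c\ell/4$ the estimate is trivial.) Squaring gives (iii) with
$$
c_t=\frac{2s\,\varphi'(1)^2\,v_1^4}{3\|u\|_{L^2}^2\,|\nabla v(x_0)|^2\,(x_0)_N}.
$$
Its properties follow from (\ref{hod}), Lemma \ref{exist} and the fact that $\min_\T s>0$.\QED

\begin{lem}\label{form}
(i) There are bilinear forms $\mathcal B_t$ on $H^1(S)$ with $\|\partial_t^\gamma\mathcal B_t\|\lp\delta_0^{-|\gamma|}$ such that, for $k,\tilde k$ supported in $\frac12W$,
$$
D^2F_h(t)[k,\tilde k]=\mathcal B_t(k\circ\Phi_t,\tilde k\circ\Phi_t).
$$
(ii) If $h$ and $\tilde h$ both satisfy (\ref{stand}), then $|\Gamma_t^h-\Gamma_t^{\tilde h}|\lp\|h-\tilde h\|_{H^2}$ on $\frac34W$.
\end{lem}

\pf On $W$ one has $J=1$, $DJ[k]=\Delta_Sk+nk$ and $Dp[k]=\partial_\nu u'-nkp+\nabla p\cdot\nabla k$. Therefore
$$
-\|u\|_{L^2}^2\,D^2F_h[k,\tilde k]=\int_S\big(2p\tilde k\,\partial_\nu u'-np^2k\tilde k-p^2\nabla k\cdot\nabla\tilde k\big)+2DF_h[\tilde k]\int uu'.
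$$
Pull back by $T_h\circ\Phi_t$ this formula, the weak form of (\ref{shape}), and the weak definition of $\partial_\nu u'$. The coefficient $\sgn u$ becomes $\sgn y_1$, which is independent of $t$. By (\ref{hod}), (\ref{reg}) and (\ref{tame}), the $\gamma$-th $t$-derivative of every other coefficient is $O(\delta_0^{-|\gamma|})$ in $L^\infty$, and that of $p\circ\Phi_t$ is $O(\delta_0^{-|\gamma|})$ in $C^1$. Since (\ref{shape}) is uniformly invertible, its solution operator obeys the same bounds. This proves (i).

For (ii), use (\ref{shape}) along the segment from $h$ to $\tilde h$, with $k=\tilde h-h$. Here $u'=0$ on $W$. So (\ref{weak}) and the local boundary $W^{2,q}$ estimates give $|\partial_\nu u'|\lp\|k\|_{H^2}$ on $\frac34W$. The derivative of $\Gamma_t$ along the segment is $-\partial_\nu u'/\partial_{\theta_1}p$, and the denominator is bounded away from zero.\QED

\section{The elementary deformations}

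We now construct deformations which prescribe a jet of $F_h$ at one point and have almost no first order effect elsewhere. Fix an integer $m$, on which all constants may depend. For $0\le d\le m$ choose a real Schwartz function $\Theta_d$ on $\R$, with Fourier transform supported in $\{1\le|\cdot|\le2\}$, such that $\Theta_d(q)=q^d+O(|q|^{m+1})$ at $0$. This only prescribes finitely many moments of the Fourier transform. Put $\Psi_d=-\Theta_d^{(5)}/48$. All moments of $\Psi_d$ vanish, and
\begin{equation}\label{five}
\int\Psi_d(\tau)\,(\tau-q)^3|\tau-q|\,d\tau=\Theta_d(q).
\end{equation}
Let $\vartheta=\vartheta_0(\theta_1)\vartheta_1(\theta')$ be supported in $\frac12W$, with nonnegative factors equal to $1$ on $\frac14W$. All such cut-off functions are obtained from fixed ones by translation and dilation. For $t_0\in\T'$ and a multi-index $|\gamma|\le m$, set
\begin{equation}\label{wave}
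\tilde\psi_{t_0}^\gamma(\theta)=\delta^{-5}\,\vartheta(\theta)\,Y_{t_0}(\theta')^\gamma\,\Psi_{|\gamma|}\Big(\frac{\theta_1-\Gamma_{t_0}(\theta')}\delta\Big).
\end{equation}

\begin{prop}\label{waves}
For small $\delta$ there are unique combinations $\psi_{t_0}^\gamma=\sum_{|\alpha|\le m}a_{\gamma\alpha}(t_0)\tilde\psi_{t_0}^\alpha$ such that
\begin{equation}\label{dual}
(\delta\partial_t)^\alpha DF_h(t)[\psi_{t_0}^\gamma]\Big|_{t=t_0}=
\begin{cases}1&\mbox{if }\alpha=\gamma,\\0&\mbox{if }\alpha\ne\gamma,\end{cases}
\qquad|\alpha|,|\gamma|\le m.
\end{equation}
They have the following properties.
\begin{enumerate}
\item[(i)] The derivatives of order $l$ of $a_{\gamma\alpha}$ are $\lp\delta_0^{-l}$, and $\|\psi_{t_0}^\gamma\|_l\lp\delta^{-5-l}$.
\item[(ii)] $|(\delta\partial_t)^\alpha DF_h(t)[\psi_{t_0}^\gamma]|\lp1$ on $Q(t_0,\delta)$, for every $\alpha$.
\item[(iii)] If $|t-t_0|\ge\delta^{1-\epsilon}$ for a fixed $\epsilon>0$, then $DF_h(t)[\psi_{t_0}^\gamma]$ is negligible. So is $\langle\psi_t^\alpha,\psi_{t_0}^\gamma\rangle_{H^2}$ when $t\in\T'$.
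\end{enumerate}
\end{prop}

\pf Let $f_\gamma(q,t_0)=DF_h(t_0+\delta q)[\tilde\psi_{t_0}^\gamma]$ for $|q|\le1$. In the variable $\sigma=\theta_1-\Gamma_{t_0+\delta q}$, the argument of $\Psi_{|\gamma|}$ is
$$
\frac\sigma\delta+\int_0^1q\cdot Y_{t_0+\tau\delta q}\,d\tau=\frac\sigma\delta+q\cdot Y_{t_0}+O(\delta).
$$
Lemma \ref{kernel} (i), (ii) shows that $|\partial_q^\alpha\partial_{t_0}^{\alpha'}f_\gamma|\lp\delta^{-5}\delta_0^{-|\alpha'|}$. Next insert the expansion of Lemma \ref{kernel} (iii). The polynomial has a negligible contribution, since the moments of $\Psi_{|\gamma|}$ vanish and $\vartheta_0=1$ near the nodal set. By (\ref{five}),
\begin{equation}\label{model}
\Big|f_\gamma(q,t_0)-\int\vartheta_1c_{t_0}Y_{t_0}^\gamma\,\Theta_{|\gamma|}(q\cdot Y_{t_0})\,d\theta'\Big|\lp\delta^{1/2}.
\end{equation}
By (\ref{interp}), (\ref{model}) also holds for all $q$-derivatives. Applied in the variables $(q,t_0/\delta_0)$, (\ref{interp}) gives $|\partial_q^\alpha\partial_{t_0}^{\alpha'}f_\gamma|\lp\delta_0^{-|\alpha'|}$.

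So, up to an error $\lp\delta^{1/2}$, the matrix $(\partial_q^\alpha f_\gamma(0,t_0))_{|\alpha|,|\gamma|\le m}$ is block diagonal, with blocks
$$
\Big(d!\int\vartheta_1c_{t_0}Y_{t_0}^{\alpha+\gamma}\,d\theta'\Big)_{|\alpha|=|\gamma|=d}.
$$
These are Gram matrices. Write $Y=(Y_1,Y')$. By Lemma \ref{move}, $\theta'\mapsto Y'/Y_1$ is $C^1$ close to $-\theta'/\tau_0$. Hence, for a homogeneous polynomial $\Pi$ of degree $d$, the integral $\int\vartheta_1c_{t_0}\Pi(Y)^2$ is at least a constant times the integral of $\Pi(1,\cdot)^2$ over a ball of radius $c\ell$ in a fixed bounded set. It is therefore at least $c\,\ell^{n-1+2d}|\Pi|^2$. The full matrix is thus invertible for small $\delta$, with inverse $\lp1$. This proves (\ref{dual}), (i) and (ii).

To prove (iii), put $d=|t-t_0|$ and $H=\Gamma_t-\Gamma_{t_0}$. Then $|\partial^\alpha H|\lp d$ by Lemma \ref{kernel}, and $|H|+|\nabla H|\ge cd$ by (\ref{transv}). Up to a factor at most $\delta^{-14}$, both quantities are finite sums of integrals
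$$
\int A(\sigma,\theta')\,\Psi\Big(\frac{\sigma+H(\theta')}\delta\Big)\,d\sigma\,d\theta'.
$$
Here $\Psi$ is some $\Psi_j$ or one of its derivatives, and $A$ has compact support with all $|(\sigma\partial_\sigma)^l\partial_{\theta'}^\alpha A|\lp1$. We split the integral with a cut-off function of $H/d$.

Where $|H|\le cd/2$ we have $|\nabla H|\ge cd/2$. We write $\Psi$ as a Fourier integral and integrate by parts in $\theta'$. Where $|H|\ge cd/4$, we may insert a cut-off to $|\sigma+H|\le cd/8$, with negligible error. There $|\sigma|\ge cd/8$, and we integrate by parts in $\sigma$, using that $\Psi$ has Schwartz primitives of every order. In both cases each integration gains a factor $\delta/d\le\delta^\epsilon$.\QED

Write $\psi_{t_0}=\psi_{t_0}^0$. Fix a smooth function $0\le\varpi\le1$ supported in the interior of $\T'$ and equal to $1$ on $\T''$. The mean second variation is
$$
I^h(t)=\int\varpi(t')^2\,D^2F_h(t)[\psi_{t'},\psi_{t'}]\,dt'.
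$$
The next proposition shows that $I^h$ varies only at the scale $\delta_0$ of $h$, although the $\psi_{t'}$ oscillate at the finer scale $\delta$. It will be used only in section 6.

\begin{prop}\label{mean}
(i) $|\partial_t^\gamma I^h|\lp\delta^{-14}\delta_0^{-|\gamma|}$ for every $\gamma$.

(ii) If $h$ and $\tilde h$ satisfy (\ref{stand}) and $\|h-\tilde h\|_{H^2}\le\delta^L$, then $|I^h-I^{\tilde h}|\lp\delta^{L-30}$.
\end{prop}

\pf Fix $\epsilon>0$ and put $d=\delta^{1-\epsilon}/\delta_0$. Let
$$
\mathcal C(\theta,\tilde\theta)=\int\varpi^2\psi_{t'}(\theta)\psi_{t'}(\tilde\theta)\,dt',\qquad\mathcal D=\partial_{\theta_1}+\partial_{\tilde\theta_1}.
$$
We claim that, for a suitable $C_0$, all derivatives of $\mathcal C$ are negligible where $|\theta-\tilde\theta|\ge C_0d$, and that everywhere
\begin{equation}\label{cov}
|\partial^\alpha\mathcal D^l\mathcal C|\lp\delta^{-10-|\alpha|}(d/\delta)^l.
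\end{equation}
Write $t'=(s',\xi')$. Since $\tau_0\ne0$, we may replace $s'$ by the variable $\tau=\Gamma_{t'}(\theta')$. Then $\mathcal C$ is a finite sum of terms
$$
\delta^{-10}\int A\,\Psi_i\Big(\frac{\theta_1-\tau}\delta\Big)\Psi_j\Big(\frac{\tilde\theta_1-\tau-H}\delta\Big)\,d\tau\,d\xi',\qquad H=\Gamma_{t'}(\tilde\theta')-\Gamma_{t'}(\theta').
$$
The amplitude $A(\theta,\tilde\theta,\tau,\xi')$ has compact support, and its derivatives of order $l$ are $\lp\delta_0^{-l}$. By Lemmas \ref{move} and \ref{kernel},
$$
|H|\le C|\theta'-\tilde\theta'|,\qquad|\nabla_{\xi'}H|\ge\tfrac12|\theta'-\tilde\theta'|,\qquad
|\partial_{\tau,\xi'}^\alpha H|\lp|\theta'-\tilde\theta'|\,\delta_0^{1-|\alpha|}\quad(\alpha\ne0).
$$
Each derivative in $(\theta,\tilde\theta)$ costs at most $\delta^{-1}$. If $|\theta'-\tilde\theta'|\ge d$, write $\Psi_j$ as a Fourier integral and integrate by parts in $\xi'$. Each integration gains $\delta/(d\delta_0)=\delta^\epsilon$, so the term is negligible. Suppose now that $|\theta'-\tilde\theta'|\le d$. If $|\theta-\tilde\theta|\ge C_0d$, the arguments of $\Psi_i$ and $\Psi_j$ differ by at least $d/\delta\ge\delta^{-\epsilon}$, and the term is again negligible. In any case, after the translation $\tau\mapsto\tau+\theta_1$, the operator $\mathcal D$ acts only on $A$ and on $H/\delta$. Each application therefore costs at most $d/\delta$. This proves the claim.

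Next let $\mathcal C_t(y,\tilde y)=\mathcal C(\Phi_ty,\Phi_t\tilde y)$, which has compact support in $\frac34W\times\frac34W$. By the chain rule, $\partial_t^\gamma\mathcal C_t$ is a sum of terms
$$
(\mathcal D^i\partial_{\tilde\theta_1}^j\mathcal C)(\Phi_ty,\Phi_t\tilde y)\ \prod_{l\le i}\partial_t^{\gamma_l}w_t(y)\prod_{i<l\le i+j}\big(\partial_t^{\gamma_l}w_t(\tilde y)-\partial_t^{\gamma_l}w_t(y)\big),
$$
where $\gamma_l\ne0$ and $\sum\gamma_l=\gamma$. Such a term is negligible unless $|y-\tilde y|\le Cd$. In that region each difference is $\lp d\,\delta_0^{1-|\gamma_l|}$. As $1/\delta_0\le d/\delta$, (\ref{cov}) gives $|\partial_t^\gamma\mathcal C_t|\lp\delta^{-10}(d/\delta)^{|\gamma|}$. By Lemma \ref{kernel} (i) we may differentiate further, up to twice in each of $y_1,\tilde y_1$ and up to $n$ times in each of $y',\tilde y'$. Each such derivative costs at most $\delta^{-1}$.

Expand $\mathcal C_t$ in a Fourier series on a fixed torus, with frequencies $\nu,\tilde\nu\in\mathbb Z^n$. The sum of $(1+|\nu|)^2(1+|\nu_1|)^{-4}(1+|\nu'|)^{-2n}$ converges. So Parseval's identity and the Cauchy--Schwarz inequality give
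$$
\sum(1+|\nu|)(1+|\tilde\nu|)\,|\partial_t^\gamma\widehat{\mathcal C}_t(\nu,\tilde\nu)|\lp\delta^{-2n-14}(d/\delta)^{|\gamma|}.
$$
By Lemma \ref{form} (i), $I^h(t)$ is obtained by applying $\mathcal B_t$ termwise to this series, after multiplying the exponentials by a fixed cut-off function. Since $\epsilon$ is arbitrary, $|\partial_t^\gamma I^h|\lp\delta^{-2n-14}\delta_0^{-|\gamma|}$. Lemma \ref{second} gives $|I^h|\lp\delta^{-14}$, and (i) follows from (\ref{interp}).

For (ii) we compare the objects attached to $h$ and $\tilde h$. By Lemma \ref{form} (ii) and (\ref{interp}), the derivatives of order $l$ of $\Gamma^h-\Gamma^{\tilde h}$ in $(t,\theta')$ are $\lp\delta^{L-l}$. Hence the functions (\ref{wave}) differ by $\lp\delta^{L-6-l}$ in $C^l$. By Lemma \ref{second} the functions $f_\gamma$ then differ by $\lp\delta^{L-7}$. By (\ref{interp}) so do their $q$-derivatives, and therefore so do the coefficients $a_{\gamma\alpha}$. Thus $\|\psi_{t'}^h-\psi_{t'}^{\tilde h}\|_2\lp\delta^{L-14}$. By Lemma \ref{second} again, changing $\psi_{t'}$ alters the integrand of $I^h$ by $\lp\delta^{L-21}$, and changing $D^2F_h$ alters it by $\lp\delta^L\|\psi_{t'}\|_{10}^2\lp\delta^{L-30}$.\QED

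\section{A smooth domain with uncountably many eigenvalues}

In this section we show how to flatten the reduced function near finitely many points, and we give a first application.

Each deformation will be smoothed, so that the constants do not deteriorate during the iteration. Fix a Schwartz kernel on $\R^n$ whose Fourier transform equals $1$ near the origin. For $k$ supported in $\frac12W$ and $d\le\ell$, define $\mathcal S_dk$ by convolving $k$ with this kernel at scale $d$, and multiplying by a cut-off function supported in $W$ and equal to $1$ on $\frac12W$. Then
\begin{equation}\label{smooth}
\|\mathcal S_dk\|_l\le K_l\,d^{-l}\|k\|_0,
\end{equation}
where $K_l$ depends only on $N$ and $l$. If $\|k\|_l\lp\delta^{-L-l}$ for all $l$, and $d\le\delta^{1+\epsilon}$ for a fixed $\epsilon>0$, then $\mathcal S_dk-k$ is negligible in every $C^l$, by Taylor's formula.

From now on $\e=10^{-4}$. Within a single step all scales are fixed powers of a small number $\rho$, so that $\lp$ has the same meaning for each of them.

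\begin{prop}\label{flat}
Fix $b\ge20$ and put $\delta=\rho^{1+2\e}$, $R=\rho^{1+3\e}$. Let $h$ be $\delta$-regular and vanish on a window $W$ with $\ell\ge1/|\log\rho|$. Let $G\in C^\infty(\T)$ satisfy $|\partial^\gamma G|\lp\delta^{-|\gamma|}$ for all $\gamma$. Consider at most $M\le\rho^{20-b}$ points $t_i\in\T'$, at mutual distances at least $\rho/8$, and numbers $c_i$ such that
$$
|G-c_i|\le\rho^b\quad\mbox{on }Q(t_i,\delta).
$$
If $\rho$ is small enough, there is $k\in C_c^\infty(W)$ with
$$
\|k\|_l\le K_lM\rho^{b-6}R^{-l}\quad(l\ge0),\qquad\|k\|_{H^2}\le M^{1/2}\rho^{b-8},
$$
$$
|G+F_{h+k}-F_h-c_i|\le M\rho^{2b-15}\quad\mbox{on }Q(t_i,R).
$$
The threshold for $\rho$ depends only on $N$, $b$ and the constants in the bounds for $\partial^\gamma G$.
\end{prop}

\pf Take $m\ge b/\e$ and $\delta_0=\delta$ in Proposition \ref{waves}. By (\ref{interp}), $|(\delta\partial)^\gamma(G-c_i)|\lp\rho^b$ on $Q(t_i,\delta)$. Put
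$$
k^0=-\sum_i\sum_{|\gamma|\le m}\big[(\delta\partial)^\gamma(G-c_i)\big](t_i)\,\psi_{t_i}^\gamma,\qquad k=\mathcal S_Rk^0.
$$
Then $\|k^0\|_0\lp M\rho^b\delta^{-5}$. By Proposition \ref{waves} (iii), $\|k^0\|_{H^2}\lp M^{1/2}\rho^b\delta^{-7}$. Since $k-k^0$ is negligible, the bounds on $k$ follow.

On $Q(t_i,R)$, the terms of $k^0$ attached to the other points have a negligible first order effect. The sum of $G-c_i$ and of the first order effect of the terms attached to $t_i$ has zero $m$-jet at $t_i$, by (\ref{dual}). By Taylor's formula and Proposition \ref{waves} (ii), this sum is $\lp\rho^b(R/\delta)^{m+1}\le\rho^{2b}$. Finally $\|k\|_{10}\le\rho^3$, and Lemma \ref{second} gives $|F_{h+k}-F_h-DF_h[k]|\lp M\rho^{2b}\delta^{-14}$.\QED

Both of our constructions use the scales
\begin{equation}\label{scales}
\rho_j=\rho_{j-1}^{1.05},\qquad R_j=\rho_j^{1+3\e},
\end{equation}
and a fixed sequence of disjoint windows $W_1,W_2,\dots$ with radii $\ell_i=c/i^2$. For small $\rho_0$ we have $\ell_i\ge1/|\log\rho_j|$ whenever $i\le2j$. The passage to the limit is the same in both cases.

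\begin{lem}\label{limit}
Let $Q_j$ be nested cubes in $\T$ of half sides $R_j$, with common point $(s,\xi')$. Suppose that $\|h\|_{10}\le\e_0/2$, $\|h-h_j\|_{10}=O(R_j^2)$, and $F_{h_j}-F_0=c_j+O(R_j^2)$ on $Q_j$. Then $(\mu+s,\mu-s)$ belongs to the Fu\v cik spectrum of $\Omega_h$, where $\mu=\mu_0(s)+\lim c_j$.
\end{lem}

\pf The $C^2$ function $F_h-F_0$ equals $c_j+O(R_j^2)$ on $Q_j$. Its gradient is therefore $O(R_j)$ on $Q_j$, and vanishes at the common point. Apply Lemma \ref{crit}.\QED

\begin{theo}\label{cantor}
For every $N\ge3$ there exist a bounded uniformly convex $C^\infty$ domain in $\R^N$ and $s>0$ such that $\{\mu:(\mu+s,\mu-s)\in\Sigma\}$ contains a Cantor set. In particular $\Sigma$ is not contained in a countable union of nonincreasing curves.
\end{theo}

\pf Take $\rho_0$ small, so that in particular $2^j\le1/\rho_j$. Choose integers $b_j\ge30$ with $b_j\le b_{j+1}\le b_j+1$. We let them tend to infinity so slowly that $\rho_j$ is below the threshold of Proposition \ref{flat} for $b=b_j$ and $G=F_h-F_0$. The required bounds on $G$ are uniform, by (\ref{tame}).

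We construct $R_j$-regular functions $h_j$ supported in $W_1\cup\dots\cup W_j$, and $2^j$ labelled cubes of half side $R_j$. Their centres have the same coordinate $s$ and mutual distances at least $\rho_j$. On a cube with label $c$ we require
$$
|F_{h_j}-F_0-c|\le\tfrac12\rho_{j+1}^{b_{j+1}}.
$$
Start with $h_0=0$ and one cube in $\T''$, labelled $0$. At step $j$, replace each centre $t$, labelled $c$, by the two points $t$ and $t+(0,\rho_j,0,\dots,0)$, labelled $c$ and $c+\frac12\rho_j^{b_j}$. Proposition \ref{flat} applies in $W_j$ with $M=2^j$ and yields $h_j=h_{j-1}+k$. The new error is at most $\rho_j^{2b_j-16}\le\frac12\rho_{j+1}^{b_{j+1}}$. Moreover
$$
\|k\|_l\le K_l\,\rho_j^{b_j-7}R_j^{-l}\le\rho_j^3K_lR_j^{10-l}.
$$
Since $\sum\rho_j^3$ is small, $h_j$ is $R_j$-regular. Since $b_j\to\infty$, $h_j$ converges in $C^\infty$ to some $h$.

By Lemma \ref{limit}, the set in the statement contains $\mu_0(s)+\frac12\sum\omega_j\rho_j^{b_j}$ for every sequence $\omega_j\in\{0,1\}$. These numbers form a Cantor set. A nonincreasing curve meets a line of slope one at most once, which gives the last assertion.\QED

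\section{The open set problem}

We come to the main result.

\begin{theo}\label{main}
Let $N\ge2000$. There exist bounded uniformly convex domains $\Omega\subset\R^N$ of class $C^{[N/6]}$, arbitrarily $C^{[N/6]}$ close to the unit ball, such that the Fu\v cik spectrum of (\ref{fucik}) contains a nonempty open subset of $\R^2$. This subset can be taken in any prescribed neighbourhood of $(\lambda_2,\lambda_2)$.
\end{theo}

Proposition \ref{flat} moves $M$ values by much less than $1/M$ each, so it cannot spread them over an interval. For this we use a random deformation. Assume $n\ge1999$. Given $\rho$ and a window $W$ with $\ell\ge1/|\log\rho|$, take $\delta=\rho^{1+\e}$ and $m=2n/\e$ in section 4, and put
\begin{equation}\label{counter}
\eta=\rho^{0.93n},\qquad E^h=\frac{\eta^2}{6\rho^n}\,I^h.
\end{equation}

We need two classical inequalities, in which $c>0$ is an absolute constant. If $X_1,\dots,X_M$ are independent and $|X_i|\le1$, Hoeffding's inequality \cite{Ho} states that
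$$
\mathbb P\Big(\Big|\sum(X_i-\mathbb EX_i)\Big|>\tau\Big)\le2\exp(-c\tau^2/M).
$$
If moreover $\mathbb EX_i=0$ and $A$ is an $M\times M$ matrix, the Hanson--Wright inequality (cf. Theorem 1.1 of \cite{RV}) states that
$$
\mathbb P\big(|X\cdot AX-\mathbb E\,X\cdot AX|>\tau\big)\le2\exp\Big(-c\min\Big\{\frac{\tau^2}{\|A\|_{HS}^2},\frac\tau{\|A\|}\Big\}\Big).
$$

\begin{prop}\label{random}
Let $h$ be $\rho$-regular and vanish on $W$. Let $\mathcal Q$ be a family of disjoint cubes in $\T''$ of half side $R^-=\rho^{(1+3\e)/1.05}$. If $\rho$ is small enough, depending only on $N$, there exist $g\in C_c^\infty(W)$, at most $\rho^{-n}$ points $t_i=(s_i,\xi_i')$ at mutual distances at least $\rho/8$, and numbers $|\omega_i|\le1$, with the following properties.
\begin{enumerate}
\item[(i)] $\|g\|_l\le K_l\,\rho^{0.43n-6}\rho^{-(1+2\e)l}$ for all $l\ge0$.
\item[(ii)] Each $Q(t_i,\rho^{1+2\e})$ lies in a cube of $\mathcal Q$, and on it
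$$
|F_{h+g}-F_h-E^h-\eta\omega_i|\le\rho^{1.25n}.
$$
\item[(iii)] Let $Q\in\mathcal Q$ have centre $(s_*,\xi_*')$, and let $|s-s_*|\le R^-/2$, $|\omega|\le1$. Then for some $t_i\in Q$,
$$
|s-s_i|\le\tfrac12\rho^{1+3\e},\qquad|\omega-\omega_i|\le\eta^{0.05}.
$$
\end{enumerate}
\end{prop}

\pf Tile $\R^n$ by cubic cells of side $\rho$, and shift every second column of cells by $\rho/2$ in the $s$ direction. At most $\rho^{-n}$ cells meet $\T'$. In each of them choose a point $t_i$ uniformly, together with a number $\omega_i$ uniform in $[-1,1]$, all independently. Set
$$
X=\sum_i\omega_i\varpi(t_i)\psi_{t_i},\qquad g=\eta\,\mathcal S_{\rho^{1+2\e}}X.
$$
Then $g-\eta X$ is negligible in every $C^l$. All the points are used in this sum. For the statement we retain only those whose cell lies in a cube of $\mathcal Q$ and which are at distance at least $\rho/8$ from the boundary of their cell. We show that (i)--(iii) hold with probability tending to $1$ as $\rho\to0$.

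For fixed $\theta$, we have $|\psi_{t_i}(\theta)|\lp\delta^{-5}$. By Hoeffding's inequality, $|X(\theta)|\le\frac12\rho^{-n/2-6}$ outside an event of probability at most $2\exp(-1/\rho)$. The Lipschitz constant of $X$ is always bounded by a fixed power of $1/\rho$. A union bound over a net with polynomially many points therefore gives $\|X\|_0\le\rho^{-n/2-6}$. By (\ref{smooth}), this implies (i).

Now fix $t$ and let $A_{ij}=\varpi(t_i)\varpi(t_j)D^2F_h(t)[\psi_{t_i},\psi_{t_j}]$. Each point has a bounded number of others within distance $\rho$. By Proposition \ref{waves} (i) and (iii), the $H^2$ Gram matrix of the $\psi_{t_i}$ has norm $\lp\delta^{-14}$. So Lemma \ref{second} gives
$$
\|A\|\lp\delta^{-14},\qquad\|A\|_{HS}\lp\rho^{-n/2}\delta^{-14}.
$$
Conditionally on the points, $D^2F_h(t)[X,X]=\sum A_{ij}\omega_i\omega_j$ has mean $\frac13\sum A_{ii}$, and we apply the Hanson--Wright inequality. The $A_{ii}$ are independent and their sum has mean $\rho^{-n}I^h(t)$; to them we apply Hoeffding's inequality. Outside an event of probability at most $4\exp(-1/\rho)$ we obtain
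\begin{equation}\label{conc}
\big|D^2F_h(t)[X,X]-\tfrac13\rho^{-n}I^h(t)\big|\le\rho^{-n/2-15}.
\end{equation}
By Lemma \ref{exist}, both terms have polynomially bounded Lipschitz constants in $t$. Using a net again, we get (\ref{conc}) for all $t\in\T$, up to a factor $2$. Taylor's formula and (i) now give
$$
F_{h+g}-F_h=\eta\,DF_h[X]+E^h+O(\rho^{1.36n-15})+O(\rho^{1.29n-49}),
$$
where the last term bounds $C\|g\|_{10}^3$. For a retained point $t_i$, Proposition \ref{waves} shows that $|DF_h[X]-\omega_i|\lp\rho^{\e(m+1)}\le\rho^{2n}$ on $Q(t_i,\rho^{1+2\e})$. Since $n\ge1999$, (ii) follows.

Finally fix $Q$, $s$ and $\omega$ as in (iii). Because the columns are staggered, $Q$ contains at least $c(R^-/\rho)^{n-1}$ cells whose $s$-interval contains $[s-\rho/4,s+\rho/4]$. For each of them, the probability that $t_i$ is retained and that the inequalities of (iii) hold with half their right-hand sides is at least $c\rho^{3\e}\eta^{0.05}$. These events are independent. As $R^-/\rho\ge\rho^{-0.0473}$, the sum of their probabilities is at least
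$$
c\,\rho^{-0.0473(n-1)+0.0003+0.0465n}\ge1/\rho.
$$
So they all fail with probability at most $\exp(-1/\rho)$. A union bound over the cubes $Q$ and over a net of pairs $(s,\omega)$ gives (iii).\QED

The available bound for $E^h$ is about $\rho^{0.86n}$, which is larger than $\eta$ itself and far beyond the reach of Proposition \ref{flat} at the scale $\rho$. We shall include this term in the function to be flattened eight steps before it is created. At that time it is small enough, and by Proposition \ref{mean} it is also smooth enough.

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} We use the scales (\ref{scales}) and put $\eta_j=\rho_j^{0.93n}$. For $l\ge9$, let $E_l^h$ be the function (\ref{counter}) formed with $\rho=\rho_l$ and $W=W_{2l-1}$. For $l\le8$, put $E_l^h=0$. Define
$$
G_j^h=F_h-F_0+\sum_{l=j+1}^{j+8}E_l^h.
$$
We construct $R_j$-regular functions $h_j$ supported in $W_1\cup\dots\cup W_{2j}$, and finite families $\mathcal Q_j$ of disjoint cubes $Q\subset\T''$ of half side $R_j$, with labels $c(Q)$, such that
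\begin{equation}\label{ind}
|G_j^{h_j}-c(Q)|\le\rho_j^{1.3n}\quad\mbox{on each }Q\in\mathcal Q_j.
\end{equation}
For $j=0$ take $h_0=0$ and a single cube labelled $0$. Then $G_0^{h_0}=0$.

Let $j\ge1$ and write $\rho=\rho_j$, $h=h_{j-1}$. The step involves only the scales $\rho_{j-1},\dots,\rho_{j+8}$, which are fixed powers of $\rho$. All smallness conditions below are therefore independent of $j$, and they hold if $\rho_0$ is small.

\medskip
\emph{Spreading the labels.} If $j\ge9$, apply Proposition \ref{random} with $W=W_{2j-1}$ and $\mathcal Q=\mathcal Q_{j-1}$; note that $R^-=R_{j-1}$. If $j\le8$, take $g=0$ and one point $t_1$, the centre of the unique cube, with $\omega_1=0$. A point $t_i\in Q\in\mathcal Q_{j-1}$ receives the label $c_i=c(Q)+\eta_j\omega_i$. Put $\tilde h=h+g$.

Every increment added at step $i$, here or below, has $C^l$ norm at most $\rho_i^3K_ld^{10-l}$, where $d$ is its smoothing scale. Since $\sum\rho_i^3$ is small, $\tilde h$ is $\rho^{1+2\e}$-regular. We have
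$$
G_j^{\tilde h}=G_{j-1}^h+\big(F_{\tilde h}-F_h-E_j^h\big)+\sum_{l=j+1}^{j+7}\big(E_l^{\tilde h}-E_l^h\big)+E_{j+8}^{\tilde h}.
$$
We estimate the four terms on $Q(t_i,\rho^{1+2\e})$.
\begin{itemize}
\item By (\ref{ind}), the first differs from $c(Q)$ by at most $\rho^{1.3n/1.05}\le\rho^{1.23n}$.
\item The second differs from $\eta_j\omega_i$ by at most $\rho^{1.25n}$.
\item Since $\|g\|_{H^2}\le\rho^{0.43n-9}$, Proposition \ref{mean} (ii) bounds each summand of the third by $\rho_l^{0.86n-31}\rho^{0.43n-9}\le\rho^{1.25n}$.
\item Since $1.05^8>1.47$, Proposition \ref{mean} (i) bounds the fourth by $\rho^{1.47(0.86n-15)}\le\rho^{1.25n}$.
\end{itemize}
Hence $|G_j^{\tilde h}-c_i|\le\rho^{1.2n}$ on $Q(t_i,\rho^{1+2\e})$.

\medskip
\emph{Flattening.} By (\ref{tame}) and Proposition \ref{mean} (i), both used with $\delta_0=\rho^{1+2\e}$,
$$
|\partial^\gamma G_j^{\tilde h}|\lp\rho^{-(1+2\e)|\gamma|}\quad\mbox{for all }\gamma.
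$$
So Proposition \ref{flat} applies to $\tilde h$ and $G_j^{\tilde h}$ in the window $W_{2j}$, with $b=1.2n$ and $M=\rho^{-n}$. It yields $k$ with
\begin{equation}\label{ksize}
\|k\|_l\le K_l\,\rho^{0.2n-6}R_j^{-l},\qquad\|k\|_{H^2}\le\rho^{0.7n-8}.
\end{equation}
The function $h_j=\tilde h+k$ is $R_j$-regular. Let $\mathcal Q_j$ consist of the cubes $Q(t_i,R_j)$, with labels $c_i$. On such a cube,
$$
|G_j^{h_j}-c_i|\le\rho^{1.4n-15}+\sum_{l=j+1}^{j+8}|E_l^{h_j}-E_l^{\tilde h}|\le\rho^{1.4n-15}+8\rho^{1.56n-39}\le\rho^{1.3n},
$$
where we used Proposition \ref{mean} (ii) and (\ref{ksize}). This is (\ref{ind}).

\medskip
\emph{The limit domain.} For $l=[N/6]+1$ we have $0.2n-6-(1+3\e)l>3$. By (\ref{ksize}) and Proposition \ref{random} (i), $h_j$ converges in $C^l$ to a function $h$, with $\|h-h_j\|_l=O(\rho_{j+1}^3)$. In particular $\|h\|_l\to0$ as $\rho_0\to0$. So $\Omega=\Omega_h$ is uniformly convex, and $T_h$ is as close to the identity in $C^{[N/6]}$ as we wish. By (\ref{ind}) and Proposition \ref{mean} (i),
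$$
F_{h_j}-F_0=c(Q)+O(R_j^2)\quad\mbox{on }Q\in\mathcal Q_j.
$$
Thus Lemma \ref{limit} applies to every nested sequence $Q_j\in\mathcal Q_j$.

To a cube $Q\in\mathcal Q_j$ with centre $(s_*,\xi_*')$ we attach the rectangle
$$
\mathcal R(Q)=\{(s,c):|s-s_*|\le R_j/2,\ |c-c(Q)|\le\eta_{j+1}\}.
$$
Let $j\ge9$. Since $\eta_{j+1}=\eta_j^{1.05}$, Proposition \ref{random} (iii) says that the rectangle of a cube of $\mathcal Q_{j-1}$ is covered by the rectangles of the cubes of $\mathcal Q_j$ which it contains. Let $Q_8$ be the unique cube of $\mathcal Q_8$; its label is $0$. For any $(s,c)\in\mathcal R(Q_8)$ we can therefore choose nested cubes $Q_j\in\mathcal Q_j$ with $(s,c)\in\mathcal R(Q_j)$ for all $j\ge8$. Their common point has first coordinate $s$, and their labels tend to $c$. By Lemma \ref{limit},
$$
\Sigma\supset\{(\mu+s,\mu-s):|s-s_*|<R_8/2,\ |\mu-\mu_0(s)|<\eta_9\},
$$
where $s_*$ is the first coordinate of the centre of $Q_8$. This set is open and nonempty, since $\mu_0$ is continuous. It lies in a prescribed neighbourhood of $(\lambda_2,\lambda_2)$ if $\T$ is chosen close enough to the origin and $\rho_0$ is small.\QED

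\begin{rem}{\rm
Pulled back by $T_h$, the example becomes a problem $-\dv(\mathbf p(x)\nabla u)=\mathbf m(x)(au^+-bu^-)$ on the unit ball. The matrix $\mathbf p$ and the weight $\mathbf m$ are close to the identity and to $1$ in $C^{[N/6]-1}$. So the description by curves obtained in \cite{AG} for continuous coefficients does not extend to all dimensions, even for a positive weight with many derivatives.}
\end{rem}

\end{document}
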